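\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\Qpbar}{\overline{\mathbf{Q}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

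\title{Limits of trianguline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension $n$, which $p$-adic representations of $G_{\Qp}$ with generic Sen weights are $p$-adic limits of trianguline representations. The answer depends only on the differential equation attached to the representation. We also construct $n(n-1)/2$ analytic functions near a general limit. They take values in $\ZZ$ on the trianguline locus, and the closure of this locus is the set where they take values in $\Zp$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The trianguline representations of Colmez \cite{Col} fill a part of the deformation spaces of $G_{\Qp}$ which is both large and small. It is Zariski dense, by the local version of the infinite fern of Gouv\^ea and Mazur \cite{GM,Col,Kis,Che,BIP}. On the other hand, Berger and Chenevier \cite{BeCh} proved that some representations are not even potentially trianguline, by covering the trianguline ones with countably many analytic spaces of small dimension. Neither result says how these countably many pieces accumulate. Triangulinity is preserved in analytic families along which the parameters can be interpolated \cite{KPX}, and a limit of crystalline representations with bounded weights is crystalline \cite{Ber04}. The real question is therefore what happens when the slopes tend to infinity. It is the local counterpart of the question, studied by Coleman and Stein \cite{CS}, of which eigenforms are limits of eigenforms of finite slope.

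Let us call a representation $\rho : G_{\Qp} \to \GL_n(\Qpbar)$ a \emph{limit of trianguline representations} if it is the uniform limit of a sequence of trianguline $\rho_k : G_{\Qp} \to \GL_n(\Qpbar)$. We determine these limits when the Sen weights are generic, in the following sense. Let $\MM$ be the maximal ideal of the ring of integers of $\Qpbar$. If $\kappa \in \Qpbar \setminus \Zp$, then the class
\[ c(\kappa) = \bigl( \kappa(\kappa-1) \cdots (\kappa-p^N+1) \bigr)^{1/p^N} \in \Qpbar^\times / \Qp^\times (1+\MM) \]
does not depend on $N \gg 0$, and $c(-\kappa)=c(\kappa)$. We say that $(\kappa_1,\dots,\kappa_n)$ is \emph{generic} if $\kappa_a - \kappa_b \notin \Zp$ for $a \neq b$ and if the $d = n(n-1)/2$ classes $c(\kappa_a-\kappa_b)$ with $a<b$ are distinct. This is an open condition. We have $c(\kappa)=\kappa$ if $|\kappa|>1$, and $c(\kappa) = (\kappa^p-\kappa)^{1/p}$ if $\kappa^p-\kappa$ is a unit. Hence the proportion of generic elements of $\OO_E^n$ tends to $1$ as the residue field of $E$ grows. Generic weights also accumulate at every point of $\Zp^n$.

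The $(\phi,\Gamma)$-module $D$ of a representation $V$ is a vector bundle on an annulus $\cA = \{ 0 < v(X) < r_* \}$. Differentiating the action of $\Gamma$ gives Berger's connection $\nabla$ on $D$. Let $t = \log(1+X)$. We call \emph{holes} the connected components of the inverse images under $t$ of the discs $|t-z| \leq \eps |z|$, where $\eps<1$ is fixed and $z$ runs through the elements of absolute value $>p^{-1/(p-1)}$ of finitely many cosets of $\Qp^\times$. Let $\kappa_1,\dots,\kappa_n$ be the Sen weights of $V$. We say that $V$ is \emph{of Floquet type} if, for some choice of $r_*$ and of holes, $D$ is outside the holes a direct sum of $\nabla$-stable line bundles $\Lambda_1,\dots,\Lambda_n$ such that, on every affinoid, $\Lambda_a$ has generators $e$ with $\nabla e/e - \kappa_a$ arbitrarily small. Informally, the equation is solved by $\Zp$-powers of analytic functions and by the $t^{-\kappa_a}$.

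\begin{thA}
A representation $V$ of $G_{\Qp}$ with generic Sen weights is a limit of trianguline representations if and only if it is of Floquet type. In this case, it is a limit of trianguline representations having the same Sen weights as $V$, which appear in their triangulations in any order prescribed in advance.
\end{thA}

The criterion involves $\nabla$ but not $\phi$. It has the following consequence, in which the differential equation no longer appears.

\begin{thB}
A representation of $G_{\Qp}$ with generic Sen weights is a limit of trianguline representations if and only if each of its irreducible constituents is one.
\end{thB}

The proof also describes the fern near a limit. We say that $V$, of Floquet type with generic weights, is \emph{full} if for all $a<b$ there is a hole with $z \in c(\kappa_a-\kappa_b)$ across which the projector onto $\Lambda_a$ does not extend. Full representations exist for all generic weights (proposition \ref{exist}).

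\begin{thC}
Let $V$ be full. There are a polydisc $\cX$ which is a neighbourhood of $V$ in its framed deformation space, a submersion $\nu = (\nu_{ab})_{a<b} : \cX \to \mathbf{A}^d$ and a constant $C$ such that, for $y \in \cX$:
\begin{enumerate}
\item $V_y$ is a limit of trianguline representations if and only if $\nu(y) \in \Zp^d$;
\item if $V_y$ is trianguline, then $\nu(y) \in \ZZ^d$;
\item if the $\nu_{ab}(y)$ are integers outside $[-C,C]$, then $V_y$ is trianguline if and only if there is a total order on $\{1,\dots,n\}$ in which $a$ precedes $b$ exactly when $\nu_{ab}(y)>0$.
\end{enumerate}
\end{thC}

The closure of the trianguline locus is thus locally the product of $\Zp^d$ with a ball. Among the $2^d$ systems of signs, only $n!$ give trianguline representations. For $n \geq 3$, the others give smooth families of the same dimension as the branches of the fern, which lie in its closure and contain no trianguline point.

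The idea of the proofs is that of the Bohr--Sommerfeld rule. The holes are the turning points of $\nabla$, and $\nu_{ab}$ is the exponent of $\Lambda_a$ around one of them. When this exponent is an integer, an index computation forces $\Lambda_a$ or $\Lambda_b$ to extend across the hole, as Hermite polynomials do for the harmonic oscillator. We then show that the exponents can be moved freely by deforming $V$, and we use the density of the large positive integers in $\Zp$. The splitting of \S\ref{diag} is in the spirit of Dwork and Robba \cite{DR}. The index is Robba's generalized index \cite{Rob,CM}, and using an Euler characteristic to force reducibility is familiar from \cite{Kat}. The later generalizations of \cite{BeCh}, such as \cite{BDM,Con}, concern tensor operations and go in a different direction.

Our answer is not complete. We only treat the base field $\Qp$, and genericity is used in an essential way to separate the turning points. In particular, we prove nothing about Hodge--Tate representations, and so nothing about limits of crystalline representations.

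\section{The differential equation of a representation}
\label{defs}

We write $v$ and $|\cdot|$ for the valuation and absolute value, with $v(p)=1$ and $|p|=1/p$, and we put $\omega = p^{-1/(p-1)}$. The field of coefficients $E$ is a finite extension of $\Qp$, which we enlarge when needed. All radii are in $p^{\mathbf{Q}}$. Write $\Gamma = \Zp^\times = \Delta \times \gamma^{\Zp}$ with $\Delta$ finite. The open unit disc has the maps $\phi(X) = (1+X)^p-1$ and $\sigma_u(X) = (1+X)^u-1$ for $u \in \Gamma$, and the derivation $\nabla = t\, d/dt = t(1+X)\, d/dX$. We use the following standard facts.

\begin{enumerate}
\item[(a)] A family of representations of $G_{\Qp}$ over an affinoid $\cX$ gives, for $r_*$ small, a vector bundle $D$ on $\cA \times \cX$ with a continuous action of $\Gamma$ and an equivariant isomorphism $\phi^* D \simeq D$ over $\phi^{-1}(\cA)$. This is compatible with base change \cite{BeCo,KL,KPX}.
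\item[(b)] The derivative $\nabla$ of the action of $\Gamma$ commutes with $\phi$ and $\Gamma$. Its eigenvalues on the fibre of $D$ at a zero of $t$ are the Sen weights \cite{Ber02}.
\item[(c)] The functor $V \mapsto D$ is fully faithful, and it identifies the deformations of $V$ and of $D$ over local artinian $E$-algebras \cite[\S\S 2.2--2.3]{BC}.
\item[(d)] $V$ is trianguline if, after extending $E$, the bundle $D$ has a full flag stable under $\phi$ and $\Gamma$. Each graded piece has a basis on which $\Gamma$ acts by a character $\delta$ \cite{Col}. We denote this $\Gamma$-module by $\OO(\delta)$. Its connection is $\nabla+\kappa$, where $\kappa = \delta'(1)$ is the weight of $\delta$.
\end{enumerate}

On the discs and annuli used below, $\nabla$ is bounded. Hence $\sigma_\gamma^{p^m}-1$ is $\nabla$ times an invertible operator for $m \gg 0$. If $N$ is the space of sections of an equivariant bundle, we therefore have
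\begin{equation}\label{coh}
H^0(\Gamma,N) = (\ker \nabla)^\Gamma, \qquad H^1(\Gamma,N) = (\coker \nabla)^\Gamma, \qquad H^2(\Gamma,N)=0.
\end{equation}
The first two groups are also the kernel and cokernel of $\sigma_\gamma-1$ on $N^\Delta$.

Let us describe the holes. Fix a finite subset $\Sigma$ of $\Qpbar^\times/\Qp^\times(1+\MM)$ and a representative of each of its elements. Let $Z$ be the set of $\Qp^\times$-multiples $z$ of these representatives with $|z|>\omega$. A \emph{hole} $H$ is a connected component of $\{ |t-z| \leq \eps |z| \}$ for some $z \in Z$. Its \emph{class} is the class of $z$, and its \emph{size} is $|z|$. For $\eps \leq \lambda < 1$, let $H(\lambda)$ be the component of $\{|t-z| \leq \lambda|z|\}$ containing $H$, and for $\lambda>\eps$ define the \emph{open hole} $H(\lambda^-)$ using a strict inequality.

Since $t$ is a homomorphism for the multiplicative group law, these sets are translates of discs centred at $0$, so they are discs. We take $\eps$ close enough to $1$ that $H(\lambda)$ contains no other hole. An open annulus $H(\mu^-) \setminus H(\lambda)$ with $\eps \leq \lambda<\mu<1$ is called a \emph{collar} of $H$.

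Each hole lies on a circle $v(X)=r$. A closed annulus contains finitely many holes, and the radii $r<r_*$ which carry holes or zeros of $t$ lie in finitely many geometric progressions of ratio $p$. The group $\Gamma$ permutes the holes of given class and size. The inverse image of a hole under $\phi$ is a union of holes of the same class, whose size is $p$ times larger. The image of a hole under $\phi$ is a hole or meets no hole.

Let $\cU$ be the complement of the holes in $\cA$. A \emph{standard affinoid} is a closed annulus $\{ r \leq v(X) \leq r' \} \subset \cA$, whose boundary circles carry no hole and no zero of $t$, from which the $H(\lambda^-)$ have been removed for some $\lambda>\eps$. These affinoids are connected and exhaust $\cU$.

\begin{defi}
The representation $V$ is of Floquet type if, for some $r_*$, $\Sigma$ and $\eps$, we have $D\vert_{\cU} = \bigoplus_a \Lambda_a$, where $\Lambda_a$ is a $\nabla$-stable line bundle which has, on each standard affinoid and over finite extensions of $E$, generators $e$ with $|\nabla e/e - \kappa_a|$ arbitrarily small.
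\end{defi}

This property persists if we decrease $r_*$, enlarge $\Sigma$ or increase $\eps$.

\section{The operator $\nabla+\kappa$}

In this section $\kappa \notin \Zp$. Put $(\kappa)_l = \kappa(\kappa-1)\cdots(\kappa-l+1)$. Let $M_0$ be a power of $p$ such that $|M_0|$ is smaller than the distance from $\kappa$ to $\Zp$. The sequence $|\kappa-j|$ has period $M_0$. If $R$ is its geometric mean, then $|(\kappa)_l| = R^l$ when $M_0$ divides $l$, and $|(\kappa)_l| = O(R^l)$ in general. The mean of $v(\kappa-j)$ is smaller than $\sum_{i \geq 1} p^{-i}$, so that $R>\omega$. We write $\cH(y)$ for the completed residue field of a Berkovich point $y$.

\begin{lemm}\label{estimate}
There are $\eps_0<1$ and a power $M \geq M_0$ of $p$ with the following property. Let $i \in \ZZ$, and let $y$ be the Gauss point of a disc of the $t$-line of radius at least $\eps_0 |t|_y$. Then the operator $L_i = \prod_{j=0}^{M-1} (\nabla + it + \kappa - j)$ on $\cH(y)$ satisfies
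\[ \| L_i - ((it)^M + (\kappa)_M) \| \leq |p| \cdot \max(|it|_y,R)^M. \]
\end{lemm}

\begin{proof}
Let $\partial = d/dt$ and $S = \max(|it|_y,R)$. The operator $L_i$ is the conjugate of $t^M \partial^M$ by $t^\kappa \exp(it)$, so Leibniz's formula gives
\[ L_i = \sum_{k+l+m=M} \frac{M!}{k!\, l!\, m!}\, (it)^m (\kappa)_l \, t^k \partial^k. \]
We have $\|t^k \partial^k\| \leq |k!| \eps_0^{-k} \leq (k+1)(\omega/\eps_0)^k$. Choose $\eps_0$ with $\omega/\eps_0<R$. There are then $C$ and $\theta<1$, independent of $M$, such that each term without its multinomial coefficient has norm at most $C \theta^k S^M$.

Choose $K$ with $C\theta^K \leq |p|$. This deals with the terms with $k \geq K$. If $0<k<K$, or if $k=0$ and $M_0 \nmid l$, the multinomial coefficient has absolute value at most $\max(K,M_0)|M|$, which is at most $|p|/C$ for $M$ large. If $k=0$, $M_0 \mid l$ and $0<l<M$, the coefficient is divisible by $p$ and $|(it)^m(\kappa)_l| \leq S^M$. Only $(it)^M$ and $(\kappa)_M$ remain.
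\end{proof}

\begin{prop}\label{acyclic}
Assume that $c(\kappa) \in \Sigma$ and that $\eps$ is close enough to $1$.
\begin{enumerate}
\item Let $W$ be a standard affinoid or a closed annulus $H(\mu) \setminus H(\lambda^-)$. Then $\nabla+\kappa$ is bijective on $\OO(W)$. There is a constant $C$ such that $|f|_x \leq C |(\nabla+\kappa)f|_x$ for every Shilov point $x$ of $W$ and every $f \in \cH(x)$.
\item Let $\Omega$ be a finite $\Gamma$-stable union of open holes $H(\lambda^-)$ of the same class and size. Then $\nabla+\kappa$ is injective on $\OO(\Omega)$. Its cokernel is finite dimensional, and is zero unless the class is $c(\kappa)$. For every character $\eta$ of weight $\kappa$, we have $\dim H^1(\Gamma,\OO(\Omega)(\eta)) \leq 1$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\eps \geq \eps_0$ such that $\eps^M>|p|$ and such that the $M$-th roots of $-(\kappa)_M$ all lie in one disc $|t-z_0| \leq \eps|z_0|$ with $z_0 \in Z$. This is possible because they have class $c(\kappa)$ and absolute value $R>\omega$. For $i \neq 0$, the zeros of $G_i = (it)^M+(\kappa)_M$ then lie in the disc with centre $z_0/i \in Z$. Outside the discs $|t-z| \leq \eps|z|$, we have $|G_i| \geq \eps^M \max(|it|,R)^M$. By lemma \ref{estimate},
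\begin{equation}\label{dominant}
\|L_i - G_i\|_y < |G_i|_y
\end{equation}
at every Gauss point $y$ of radius at least $\eps|t|_y$ lying outside these discs.

Let $U$ be an affinoid of the $t$-line which avoids these discs and whose Shilov points are of this kind. Then $G_i$ is a unit on $U$, and (\ref{dominant}) shows that $L_i$ is invertible on $\OO(U)$ and on the fields $\cH(y)$ of its Shilov points. The factors of $L_i$ commute, so the same holds for $\nabla+it+\kappa$.

Now let $B_r = \{v(X) \geq r\}$, where the circle $v(X)=r$ carries no zero of $t$. The map $t$ makes $B_r$ a finite \'etale cover of a disc, with some group $\mu_{p^s}$. For $U$ inside this disc,
\begin{equation}\label{push}
\OO(B_r \cap t^{-1}U) = \bigoplus_{0 \leq i<p^s} (1+X)^i \OO(U),
\end{equation}
and $\nabla+\kappa$ acts on the $i$-th summand as $\nabla+it+\kappa$. The same formula holds with $\cH(y)$ in place of $\OO(U)$. This gives the estimate in (1). It also gives bijectivity on any union of components of $B_r \cap t^{-1}U$. Such are the annuli $H(\mu) \setminus H(\lambda^-)$, the circles without holes or zeros of $t$, and the discs $B_r$ with their open holes removed. The case of a standard affinoid follows from the Mayer--Vietoris sequence of the covering of $B_r$ by $B_{r'}$ and $\{r \leq v(X) \leq r'\}$, with the open holes removed.

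For (2), let $B$ be a closed disc $|t-z| \leq \mu|z|$ with $z \in Z$ and $\eps<\mu<1$. By (\ref{dominant}) and Weierstrass division, $L_i$ is injective on $\OO(B)$. Its cokernel has dimension $M$ if $i \neq 0$ and $z_0/i \in B$, and is zero otherwise. The $M$ factors of $L_i$ are conjugate under powers of the unit $t$. Hence $\nabla+it+\kappa$ is injective, with a cokernel of dimension $1$ or $0$ respectively. The same holds on open discs, since the restriction maps have dense image.

Let $U$ be the union of the open discs $|t-z|<\lambda|z|$ with the class and size of $\Omega$, and choose $r$ small. By (\ref{push}), the cokernel of $\nabla+\kappa$ on $B_r \cap t^{-1}U$ is zero unless the class is $c(\kappa)$. In that case it is a sum of lines, indexed by the $i$ modulo $p^s$ for which $|z_0/i|$ is the given size. The group $\Gamma$ is abelian and permutes these lines transitively, so each character occurs at most once. As $\Omega$ is a union of components of $B_r \cap t^{-1}U$, we conclude by (\ref{coh}).
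\end{proof}

Conjugating by $g$ shows that the estimate in (1) remains true, with the same $C$, for
\begin{equation}\label{gauge}
\nabla+\kappa+\nabla g/g+u, \qquad g \in \cH(x)^\times, \quad |u|_x<1/C.
\end{equation}
It is also unchanged when we extend $E$.

\section{Diagonalization outside the holes}
\label{diag}

From now on, $(\kappa_1,\dots,\kappa_n)$ is generic, and $\Sigma$ and $\eps$ are such that proposition \ref{acyclic} applies to all the $\kappa_a-\kappa_b$. Let $W$ be as in part (1) of that proposition. Let $N$ be a free $\OO(W)$-module of rank $n$ with a connection, normed by the choice of a basis. A decomposition $N = \bigoplus \Lambda_a$ into $\nabla$-stable lines is \emph{$\tau$-good} if each $\Lambda_a$ has a generator $e_a$ with $|\nabla e_a/e_a-\kappa_a| \leq \tau$. We denote its projectors by $\Pi_a$.

\begin{lemm}\label{perturb}
If $\tau$ is small enough in terms of $W$, the following hold.
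\begin{enumerate}
\item There is at most one $\tau$-good decomposition. If it exists, then $\nabla$ is bijective on $\Hom(\Lambda_b,\Lambda_a)$ for $a \neq b$, and every $\nabla$-stable subbundle of $N$ is a sum of some of the $\Lambda_a$.
\item Suppose that it exists and that $|\Pi_a| \leq B$ for all $a$. Let $S$ be a Banach $E$-algebra, and let $G \in \End(N) \widehat{\otimes} S$ be small enough in terms of $B$ and $W$. There is then an endomorphism $Y=O(|G|)$ such that the lines $(1+Y)\Lambda_a$ are stable under $\nabla+G$, and $\nabla+G$ multiplies $(1+Y)e_a$ by $\nabla e_a/e_a+O(|G|)$. The implied constants depend only on $B$ and $W$.
\item A $\tau$-good decomposition lifts uniquely to every deformation of $(N,\nabla)$ over a local artinian algebra.
\end{enumerate}
\end{lemm}

\begin{proof}
Given two $\tau$-good decompositions, the connection on $\Hom(\Lambda'_b,\Lambda_a)$ is $\nabla+\kappa_a-\kappa_b+u$ in a suitable basis, with $|u| \leq \tau$. For $a \neq b$ and $\tau$ small, it is bijective on $\OO(W)$, and it satisfies the estimate (\ref{gauge}) at each Shilov point $x$. This gives uniqueness. It also shows that the $\Lambda_a \otimes \cH(x)$ are pairwise non-isomorphic, which gives the last assertion of (1).

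For (2), we solve $(\nabla+G)(1+Y) = (1+Y)(\nabla+Q)$ with $Y$ off-diagonal and $Q$ diagonal. This means
\[ Q = (G+GY)_{\mathrm{diag}}, \qquad [\nabla,Y] = YQ-(G+GY)_{\mathrm{off}}. \]
On each line $\Hom(\Lambda_b,\Lambda_a)$, the estimate $|f|_x \leq C|\nabla f|_x$ does not depend on the choice of a generator. Hence the inverse of $[\nabla,\cdot]$ on off-diagonal endomorphisms has norm bounded in terms of $B$ and $W$, and the fixed point theorem applies.

In (3), the entries of $G$ are in the maximal ideal and the same iteration terminates. Uniqueness follows from the injectivity in (1).
\end{proof}

\begin{prop}\label{necessary}
If $V$ has Sen weights $\kappa_1,\dots,\kappa_n$ and is a limit of trianguline representations $V_k$, then $V$ is of Floquet type.
\end{prop}

\begin{proof}
For $k \gg 0$, the $V_k$ are points of an affinoid neighbourhood of $V$ in its framed deformation space, and they converge to $V$. Let $W$ be a standard affinoid. By (a), we can identify $D_k\vert_W$ with $D\vert_W$ so that $\nabla_k-\nabla \to 0$. Number the Sen weights $\kappa_{a,k}$ of $V_k$ so that $\kappa_{a,k} \to \kappa_a$. For $k \gg 0$, the operators $\nabla+\kappa_{a,k}-\kappa_{b,k}$ with $a \neq b$ are bijective on $\OO(W)$. The triangulation of $D_k$ therefore splits over $W$ as a module with connection. We get a basis $e_{a,k}$ with $\nabla_k e_{a,k} = \kappa_{a,k}e_{a,k}$.

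Let us show that the projectors $\Pi_{a,k}$ are bounded independently of $k$. It is enough to do so at a Shilov point $x$. Choose an orthonormal basis of $D \otimes \cH(x)$ adapted to the triangulation of $D_k$. The matrix of $\nabla_k$ in this basis is upper triangular and bounded independently of $k$. Its diagonal entries $m_1,\dots,m_n$ are, in some order, of the form $\kappa_{a,k}+\nabla g_a/g_a$. The matrix $(\pi_{ij})$ of $\Pi_{a,k}$ is upper triangular, with diagonal entries $0$ and $1$. Since $\Pi_{a,k}$ is horizontal, $(\nabla+m_i-m_j)\pi_{ij}$ is a linear combination, with bounded coefficients, of entries closer to the diagonal. The estimate (\ref{gauge}) and induction on $j-i$ give the bound.

We can now apply lemma \ref{perturb}(2) to $\nabla_k$ and $G=\nabla-\nabla_k$. It shows that $(D\vert_W,\nabla)$ has a $\tau_k$-good decomposition with $\tau_k \to 0$. By uniqueness, this decomposition is independent of $k \gg 0$, is defined over $E$, and is compatible with enlarging $W$.
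\end{proof}

\section{Extension across a hole}

Let $\Omega$ be the $\Gamma$-orbit of an open hole $H(\mu^-) \subset \cA$, and let $\Omega^\circ$ be the orbit of a collar $H(\mu^-) \setminus H(\lambda)$. Let $N$ be the restriction to $\Omega$ of a $(\phi,\Gamma)$-module of rank $n$. Assume that $N$ has, on the collar, a basis $e_1,\dots,e_n$ with $\nabla e_a = \kappa_a e_a$.

By proposition \ref{acyclic}, the solutions of $\nabla e=\kappa_a e$ on the collar are the constant multiples of $e_a$. The stabilizer of $H$ thus acts on $e_a$ by a character. Extend it to a character $\delta_a$ of $\Gamma$, which has weight $\kappa_a$. Translating $e_a$ to the other collars, we get
\[ N\vert_{\Omega^\circ} \simeq \textstyle\bigoplus_a \OO(\delta_a). \]
Let $e_a^*$ be the dual basis, and put
\[ h_a = \sum_{b \neq a} \dim H^1(\Gamma,\OO(\Omega)(\delta_b/\delta_a)). \]
By genericity, the class of $H$ is $c(\kappa_a-\kappa_b)$ for at most one pair $\{a,b\}$, which we call the \emph{pair of $H$}. Proposition \ref{acyclic}(2) shows that $h_a \leq 1$, and that $h_a=0$ unless $a$ belongs to the pair of $H$.

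\begin{prop}\label{dichotomy}
At least one of $e_a$ and $e_a^*$ extends analytically to $\Omega$. If $h_a=0$, then both do.
\end{prop}

\begin{proof}
Twist by $\delta_a^{-1}$. Let $F$ and $F'$ be the Fr\'echet spaces of sections over $\Omega$ of $N(\delta_a^{-1})$ and of $\bigoplus_b \OO(\delta_b/\delta_a)$. Both are closed $\Gamma$-stable subspaces of the space $F^\circ$ of sections over $\Omega^\circ$. Let $T=\sigma_\gamma-1$, acting on $\Delta$-invariants. On $\OO(\Omega)$, the derivation $\nabla$ is a unit times $d/dX$. It is surjective and its kernel consists of the locally constant functions. By (\ref{coh}), the operator $T$ on $F'$ is Fredholm, of index $1-h_a$.

We claim that it has the same index on $F$. Choose bases of the two bundles over $\Omega$. Taking the non-negative parts of Laurent series gives projections $q : F^\circ \to F$ and $q' : F^\circ \to F'$. The restriction of $1-q'$ to $F$ extends continuously to the Banach space of sections over smaller closed discs, because the negative part of a Laurent series can be computed on any circle. It is therefore compact, and so is the restriction of $1-q$ to $F'$. This remains true after averaging $q$ and $q'$ over $\Delta$. Hence $q' : F \to F'$ and $q : F' \to F$ are inverse to each other, and commute with $T$, up to compact operators. The claim follows from the invariance of the index under compact perturbations (compare \cite[\S 8.2]{CM}).

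The kernel of $T$ on $F$ has dimension $1$ if $e_a$ extends, and is zero otherwise. If $h_a=0$, it follows that $e_a$ extends and that $T$ is surjective. If $h_a=1$, then either $e_a$ extends or $T$ is surjective.

Suppose that $T$ is surjective. The $\Gamma$-invariant linear form
\[ f \mapsto \sum_{\text{collars}} \Res \bigl( \langle e_a^*,f \rangle \, dt/t \bigr) \]
then vanishes on $F$. On $\Omega$, the form $dt/t$ is a unit times $dX$. Multiplying $f$ by polynomials on one component at a time, we see that the negative Laurent coefficients of $\langle e_a^*,f \rangle$ vanish for every $f$. This means that $e_a^*$ extends.
\end{proof}

We will also use the following remark. If the line spanned by $e_a$ extends to a subbundle over $\Omega$, then $e_a$ extends to a generator of it. Indeed, a unit on a collar whose logarithmic derivative extends to the disc is the restriction of a unit of the disc. Hence the projector $e_a \otimes e_a^*$ extends if and only if both $e_a$ and $e_a^*$ do.

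\section{Variation of the exponents}
\label{variation}

\subsection{The exponents}
Let $V$ be of Floquet type, with generic weights. By lemma \ref{perturb}(1), the projectors $\Pi_a$ on $\cU$ are compatible with $\phi$ and $\Gamma$. The representations $V$ and $V(1)$ have no Sen weight in common, so $H^2(G_{\Qp},\operatorname{ad} V)=0$. We may thus choose a neighbourhood $\cX$ of $V$ in its framed deformation space which is a polydisc. We shrink it when needed. The Sen weights are analytic functions $w_a$ on $\cX$, with $w_a(V)=\kappa_a$.

Choose $r_0<r_1<r_*$ such that no circle of radius in $p^{-k}[r_0,r_*]$, $k \geq 0$, carries a hole or a zero of $t$. Let $P = \{ r_0/p \leq v(X) \leq r_1 \}$. Each hole of $\cA$ is sent into $P$ by a unique power of $\phi$. Using $\phi$, the $\Lambda_a$ therefore extend to
\[ \cU' = \cA \setminus \bigcup_{k \geq 0} \phi^{-k}(\text{holes of } P), \]
and $\phi^{-1}(\cU') = \cU' \cap \phi^{-1}(\cA)$. By lemma \ref{perturb}(3), the decomposition over $\cU'$ lifts uniquely to every artinian deformation of $D$, compatibly with $\phi$ and $\Gamma$. We assume that each hole $H$ of $P$ contains an $E$-rational point $x_H$.

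Fix $\eps<\lambda_1<\lambda_2<\lambda_3<\lambda_4<1$, and let $W$ be $P$ with the $H(\lambda_1^-)$ removed. By lemma \ref{perturb}(2), the decomposition of $D\vert_W$ extends to a decomposition over $W \times \cX$, which is $\tau$-good at every point. By uniqueness, it is stable under $\Gamma$ and compatible with $\phi$ between the two ends of $P$.

In what follows, $H$ runs through representatives of the $\Gamma$-orbits of holes of $P$. Choose generators $f_{H,a}$ of $\Lambda_a$ over $(H(\lambda_4) \setminus H(\lambda_1^-)) \times \cX$, and put
\[ \vartheta_{H,a} = (\nabla f_{H,a}/f_{H,a}-\kappa_a)\,dt/t, \qquad \nu_{H,a} = -\Res \vartheta_{H,a} \in \OO(\cX). \]
Changing the generator changes $\nu_{H,a}$ by an integer. Since $V$ is of Floquet type, it follows that $\nu_{H,a}(V) \in \Zp$. For the same reason we can choose the $f_{H,a}$, and then shrink $\cX$, so that the $\vartheta_{H,a}$ are as small as we like. We take them so small that, on the collar $H(\lambda_3^-) \setminus H(\lambda_2)$,
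\[ \vartheta_{H,a} = -\nu_{H,a} \frac{dX}{X-x_H}+dg_{H,a} \quad \text{with } |g_{H,a}|<\omega. \]

\begin{lemm}\label{sign}
There is a constant $C$ with the following property. If $y \in \cX$ and $\nu_{H,a}(y) \in \ZZ$ for all $a$, then proposition \ref{dichotomy} applies to $D_y$ on the orbit of $H(\lambda_3^-)$, with $e_a$ a generator of $\Lambda_a$. Moreover $e_a^*$ does not extend if $\nu_{H,a}(y)>C$, and $e_a$ does not extend if $\nu_{H,a}(y)<-C$.
\end{lemm}

\begin{proof}
Take $e_a = (X-x_H)^{\nu_{H,a}(y)} \exp(-g_{H,a}) f_{H,a}$. The $f_{H,a}$ and their duals are bounded uniformly in $y$. Up to bounded factors, the norms of $e_a$ and $e_a^*$ on the circle $|X-x_H|=\varrho$ are therefore $\varrho^{\nu_{H,a}(y)}$ and $\varrho^{-\nu_{H,a}(y)}$. The norm of a section which extends to the disc is a non-decreasing function of $\varrho$, whence the result.
\end{proof}

\subsection{Independence of the exponents}
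For each $H$, consider the subsets $S$ of $\{1,\dots,n\}$ such that, for $V$, the projector $\Pi_S = \sum_{a \in S} \Pi_a$ extends across $H$. They form a boolean algebra, whose atoms we call the \emph{blocks} of $H$. Let $\cX' \subset \cX$ be the subspace where all these projectors still extend. It is Zariski closed, being defined by the vanishing of Laurent coefficients. If $S$ is a block, then $\sum_{a \in S} \nu_{H,a}$ is a constant integer on $\cX'$ near $V$, because the determinant of the image of $\Pi_S$ has a generator on the whole disc. Omit one index in each block, and let $\nu : \cX' \to \mathbf{A}^h$ be given by the remaining $\nu_{H,a}$.

\begin{prop}\label{smooth}
The map $(w,\nu) : \cX' \to \mathbf{A}^n \times \mathbf{A}^h$ is smooth at $V$.
\end{prop}

\begin{proof}
Let $A' \to A$ be a surjection of local artinian $E$-algebras with residue field $E$, whose kernel $E\iota$ is killed by $\MM_{A'}$. Let $D_A$ be a deformation of $D$ in $\cX'(A)$. Choose lifts to $A'$ of its weights and of its exponents, keeping the sum of the exponents in each block constant. By (c), it is enough to lift $D_A$ to a $(\phi,\Gamma)$-module over $A'$ with these invariants, in which the $\Pi_S$ extend. We lift it over $\cU'$ and over the holes, and then we glue.

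\emph{Over $\cU'$.} The line $\Lambda_{a,A}$ is the tensor product of $\Lambda_a$ with a deformation of the trivial $(\phi,\Gamma)$-module on $\cU'$. This deformation has a generator, since $\cU'$ is a Stein space. The logarithms of the multipliers of $\phi$ and $\Gamma$ form an additive cocycle with coefficients in $\MM_A$. Applying a linear section $\MM_A \to \MM_{A'}$ and exponentiating, we get a lift of $\Lambda_{a,A}$. Twisting by a character with values in $1+E\iota$ adjusts its weight and does not change its exponents.

To adjust the exponent at $H$, let $H_1,\dots,H_m$ be the orbit of $H$ and put
\[ F_0 = \prod_{j=1}^m (1-X/x_{H_j}), \qquad F = X^m \prod_{k \geq 0} \phi^k(F_0)^{p-1}. \]
The function $F$ is a unit on $\cU'$. Both $F_0$ and $\sigma_u(F_0)$ have one simple zero in each $H_j$ and no other zero, so $\sigma_u(F)/F$ is a constant times a function congruent to $1$ on $\cU'$. The same is true of $\phi(F)/F = (\phi(X)/X)^m F_0^{1-p}$ on $\phi^{-1}(\cA)$. We can therefore define a rank one $(\phi,\Gamma)$-module on $\cU'$ by the multipliers
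\[ 1+\iota \log(\sigma_u(F)/F), \qquad 1+\iota \log(\phi(F)/F), \]
where $\log p=0$. Its connection form is $\iota\, dF/F$. It has weight $0$, residue $(p-1)\iota$ at the $H_j$, and residue $0$ at the other holes of $P$. Replacing $\iota$ by its multiples and twisting, we obtain lifts $\Lambda_{a,A'}$ with the prescribed weights and exponents.

\emph{Over the holes.} Let $\Omega$ be the orbit of $H(\lambda_4^-)$, let $S$ be a block of $H$, and let $N = \Pi_S D\vert_\Omega$. The $\Gamma$-module $\Pi_S D_A\vert_\Omega$ lifts to $A'$, because $H^2(\Gamma,\End N)=0$. By lemma \ref{perturb}(3), each lift decomposes on the collar $H(\lambda_4^-) \setminus H$. It thus has exponents, and their sum is the constant integer above.

We can modify the lift by the cocycle whose value at $\gamma$ is an arbitrary $g \in \End(N)^\Delta$. This changes the $a$-th exponent by a fixed nonzero multiple of $\iota\,\ell_a(g)$, where $\ell_a$ is the $\Gamma$-invariant linear form
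\[ \ell_a(g) = \sum_{\text{collars}} \Res \bigl( \operatorname{tr}(\Pi_a g)\,dt/t \bigr). \]
Suppose that $\sum_{a \in S} u_a \ell_a=0$ with $u_a \in E$. As at the end of the proof of proposition \ref{dichotomy}, the endomorphism $\sum u_a \Pi_a$ then extends to $\Omega$. So do its spectral projectors, which are polynomials in it. Since $S$ is an atom, the $u_a$ are all equal. The only relation between the $\ell_a$ is thus that their sum is zero, and we can choose the lift with the prescribed exponents.

\emph{Gluing.} Let $\Omega^\circ = \Omega \cap \cU'$. Over $\Omega^\circ$ we now have two lifts of the $\Gamma$-module $\Lambda_{a,A}$. They differ by an element of $H^1(\Gamma,\OO(\Omega^\circ))$, and by (\ref{coh}) the residue identifies this group with $E$. The two lifts have the same exponent, so they are isomorphic as lifts. We glue along these isomorphisms, and along their pullbacks by $\phi^k$ over $\phi^{-k}(\Omega)$ for $k \geq 1$. The result is a vector bundle on $\cA$ over $A'$, with actions of $\phi$ and $\Gamma$, which has the required properties.
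\end{proof}

\section{The closure of the trianguline locus}

\subsection{Proof of theorem A}
One implication is proposition \ref{necessary}. Conversely, let $V$ be of Floquet type, number its weights in the desired order, and keep the notation of \S\ref{variation}. We have $\nu(V) \in \Zp^h$, and the integers larger than $C$ are dense in $\Zp$. By proposition \ref{smooth} and the implicit function theorem, there are points $y \in \cX'$ arbitrarily close to $V$ such that
\begin{equation}\label{target}
w(y)=(\kappa_1,\dots,\kappa_n), \qquad \nu(y) \in (\ZZ_{>C})^h.
\end{equation}
At such a point all the $\nu_{H,a}(y)$ are integers, including the omitted ones.

We first determine the blocks. Suppose that $a$ lies in a block of $H$ with at least two elements. Choose the omitted index to be different from $a$, and take $y$ as in (\ref{target}). By lemma \ref{sign}, the section $e_a^*$ does not extend. Proposition \ref{dichotomy} gives $h_a \neq 0$, so $a$ belongs to the pair of $H$. Hence each block of $H$ is a singleton or the pair of $H$.

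In each block $\{a,b\}$ with $a<b$, we now omit $b$, and we take $y$ as in (\ref{target}). Then $e_a^*$ does not extend, so $e_a$ does. The projectors of the blocks extend because $y \in \cX'$. It follows that each $\Lambda_1 \oplus \cdots \oplus \Lambda_j$ extends from $W$ to a subbundle of $D_y$ over $P$. This flag is stable under $\Gamma$ and compatible with $\phi$ between the two ends of $P$. Pulling it back by the powers of $\phi$, we obtain a triangulation of $D_y$. Its graded pieces have weights $\kappa_1,\dots,\kappa_n$, in this order. \qed

\subsection{Proof of theorem B}
A subfamily of a generic family of weights is generic. By theorem A, it is enough to show, for an exact sequence $0 \to V' \to V \to V'' \to 0$, that $V$ is of Floquet type if and only if $V'$ and $V''$ are.

If $V$ is of Floquet type, then by lemma \ref{perturb}(1) the bundle $D'\vert_{\cU}$ is the sum of the $\Lambda_a$ for $a$ in some set $S$. At a zero of $t$, the value of $\nabla e/e$ does not depend on the generator $e$ of $\Lambda_a$, so it is $\kappa_a$. Hence the weights of $V'$ are the $\kappa_a$ with $a \in S$, and both $V'$ and $V''$ are of Floquet type.

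Conversely, suppose that $V'$ and $V''$ are of Floquet type, and choose a common set of holes which is large enough for the weights of $V$. On a standard affinoid, $\Hom(D'',D')$ is a sum of lines on which $\nabla$ is bijective, as in lemma \ref{perturb}(1). The extension of modules with connection therefore has a unique splitting there. These splittings glue over $\cU$, and $V$ is of Floquet type. \qed

\subsection{Proof of theorem C}
Let $V$ be full. Choose a trianguline $y$ as in the proof of theorem A, and let $\OO(\delta_1),\dots,\OO(\delta_n)$ be the graded pieces of $D_y$. The splitting of $D_y$ on the collars is unique, hence equivariant, so we can use these characters in proposition \ref{dichotomy}.

For $a \neq b$, at most one orbit $\Omega$ of open holes of $P$ satisfies $H^1(\Gamma,\OO(\Omega)(\delta_a/\delta_b)) \neq 0$. Indeed, let $\Omega$ and $\Omega'$ be two such orbits. They have the same class, so for suitable $k$ and $l$ the disjoint sets $\phi^{-k}(\Omega)$ and $\phi^{-l}(\Omega')$ have the same size. The trace makes $\OO(\Omega)$ an equivariant direct summand of $\OO(\phi^{-k}(\Omega))$, and likewise for $\Omega'$. Their union then contradicts proposition \ref{acyclic}(2).

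Since $V$ is full, each pair $\{a,b\}$ with $a<b$ is a block of some $H$. For $y$, the projectors $\Pi_a$ and $\Pi_b$ do not extend across this hole, because $\Pi_a+\Pi_b$ extends and $e_a^*$ does not. Proposition \ref{dichotomy} gives $h_a=h_b=1$. The orbit of $H$ is therefore the unique one on which $\delta_a/\delta_b$ or $\delta_b/\delta_a$ has cohomology. We write $H_{ab}=H$ and $\nu_{ab}=\nu_{H_{ab},a}$. In particular $h=d$.

It also follows that, on any orbit of open holes of $P$, the module of homomorphisms between two distinct blocks of $D_y$ is a successive extension of modules $\OO(\delta_a/\delta_b)$ without cohomology. The decomposition into blocks thus lifts to every artinian deformation of $D_y$. On the collars it agrees with the one given by lemma \ref{perturb}(3). Hence $\cX'$ contains the formal neighbourhood of $y$ in the polydisc $\cX$, so that $\cX'=\cX$. By proposition \ref{smooth}, $\nu$ is a submersion after shrinking $\cX$.

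Now let $y \in \cX$ be any trianguline point. As in proposition \ref{necessary}, its triangulation splits over $W$, with a basis of eigenvectors of $\nabla$ for the eigenvalues $w_a(y)$. If $\cX$ is small enough, this decomposition is $\tau$-good, so it is the one given by the $\Lambda_a$. As $dt/t$ has no residue on a collar, the exponents of $y$ are integers. This proves (2).

If $a$ precedes $b$ in this triangulation, then $\Lambda_a$ extends across the hole of the pair $\{a,b\}$, as the intersection of the block with a step of the flag. Hence $e_a$ extends. The exponents of the two members of a block have a constant sum. After enlarging $C$, lemma \ref{sign} therefore shows that every $\nu_{ab}(y)$ outside $[-C,C]$ has the sign given by the order of the triangulation. Conversely, if the $\nu_{ab}(y)$ are integers outside $[-C,C]$ whose signs come from a total order, then the last paragraph of the proof of theorem A, applied to this order, shows that $V_y$ is trianguline. This proves (3).

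Finally, (2) and the continuity of $\nu$ show that $\nu(y) \in \Zp^d$ if $V_y$ is a limit. If $\nu(y) \in \Zp^d$, then $y$ is a limit of points of $\nu^{-1}((\ZZ_{>C})^d)$ because $\nu$ is a submersion, and these points are trianguline by (3). This proves (1). \qed

\begin{prop}\label{exist}
For all generic $(\kappa_1,\dots,\kappa_n)$, there are full representations with these Sen weights.
\end{prop}

\begin{proof}
Choose characters $\chi_a$ of $G_{\Qp}$ of weights $\kappa_a$. For $a \neq b$ we have $H^2(G_{\Qp},\chi_a/\chi_b)=0$ and $\dim H^1(G_{\Qp},\chi_a/\chi_b)=1$. The upper triangular representations with diagonal $(\chi_1,\dots,\chi_n)$ which are close to $\bigoplus \chi_a$ thus form a polydisc. They are trianguline, hence of Floquet type, and their projectors over $W$ vary analytically.

For $a<b$, the locus where $\Pi_a$ extends across all the holes of class $c(\kappa_a-\kappa_b)$ is Zariski closed in this polydisc. It is enough to show that it is proper. Consider the direct sum of a non-split extension of $\chi_b$ by $\chi_a$ with the other characters; rescaling the cocycle puts it in the polydisc. Its projector $\Pi_a$ extends across the holes of the other classes, by proposition \ref{acyclic}(2). If it extended across all the holes, it would be an endomorphism of the $(\phi,\Gamma)$-module, and the extension would split by (c).
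\end{proof}

\begin{thebibliography}{BeCh10}

\bibitem[BC09]{BC}
J.~Bella\"{\i}che and G.~Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque \textbf{324} (2009).

\bibitem[Ber02]{Ber02}
L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. \textbf{148} (2002), 219--284.

\bibitem[Ber04]{Ber04}
L.~Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. \textbf{140} (2004), 1473--1498.

\bibitem[BeCh10]{BeCh}
L.~Berger and G.~Chenevier, \emph{Repr\'esentations potentiellement triangulines de dimension $2$}, J. Th\'eor. Nombres Bordeaux \textbf{22} (2010), 557--574.

\bibitem[BeCo08]{BeCo}
L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de de Rham et monodromie $p$-adique}, Ast\'erisque \textbf{319} (2008), 303--337.

\bibitem[BDM19]{BDM}
L.~Berger and G.~Di Matteo, \emph{On triangulable tensor products of $B$-pairs and trianguline representations}, arXiv:1906.04646.

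\bibitem[BIP23]{BIP}
G.~B\"ockle, A.~Iyengar and V.~Pa\v{s}k\={u}nas, \emph{Zariski density of crystalline points}, Proc. Natl. Acad. Sci. USA \textbf{120} (2023).

\bibitem[Che13]{Che}
G.~Chenevier, \emph{Sur la densit\'e des repr\'esentations cristallines de $\mathrm{Gal}(\Qpbar/\Qp)$}, Math. Ann. \textbf{355} (2013), 1469--1525.

\bibitem[CM00]{CM}
G.~Christol and Z.~Mebkhout, \emph{Sur le th\'eor\`eme de l'indice des \'equations diff\'erentielles $p$-adiques III}, Ann. of Math. \textbf{151} (2000), 385--457.

\bibitem[CS04]{CS}
R.~Coleman and W.~Stein, \emph{Approximation of eigenforms of infinite slope by eigenforms of finite slope}, in Geometric aspects of Dwork theory, de Gruyter, 2004, 437--449.

\bibitem[Col08]{Col}
P.~Colmez, \emph{Repr\'esentations triangulines de dimension $2$}, Ast\'erisque \textbf{319} (2008), 213--258.

\bibitem[Con21]{Con}
A.~Conti, \emph{Lifting trianguline Galois representations along isogenies}, arXiv:2101.02189.

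\bibitem[DR77]{DR}
B.~Dwork and P.~Robba, \emph{On ordinary linear $p$-adic differential equations}, Trans. Amer. Math. Soc. \textbf{231} (1977), 1--46.

\bibitem[GM98]{GM}
F.~Gouv\^ea and B.~Mazur, \emph{On the density of modular representations}, in Computational perspectives on number theory, Amer. Math. Soc., 1998, 127--142.

\bibitem[Kat96]{Kat}
N.~Katz, \emph{Rigid local systems}, Ann. of Math. Studies \textbf{139}, Princeton, 1996.

\bibitem[KL10]{KL}
K.~Kedlaya and R.~Liu, \emph{On families of $(\phi,\Gamma)$-modules}, Algebra Number Theory \textbf{4} (2010), 943--967.

\bibitem[KPX14]{KPX}
K.~Kedlaya, J.~Pottharst and L.~Xiao, \emph{Cohomology of arithmetic families of $(\phi,\Gamma)$-modules}, J. Amer. Math. Soc. \textbf{27} (2014), 1043--1115.

\bibitem[Kis10]{Kis}
M.~Kisin, \emph{Deformations of $G_{\Qp}$ and $\GL_2(\Qp)$ representations}, Ast\'erisque \textbf{330} (2010), 511--528.

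\bibitem[Rob85]{Rob}
P.~Robba, \emph{Indice d'un op\'erateur diff\'erentiel $p$-adique IV}, Ann. Inst. Fourier \textbf{35} (1985), no.~2, 13--55.

\end{thebibliography}
\end{document}
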